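\documentclass[final,oneside]{amsart}

\usepackage[english]{babel}
\usepackage{enumitem}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[textheight=235mm,textwidth=160mm,top=20mm,headsep=8mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\nnd}{\mathbb{S}^{+}}
\newcommand{\K}{\mathcal{X}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\err}{err}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

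\begin{document}
\sloppy

\title[The size of semidefinite relaxations for polynomial design]{The size of semidefinite relaxations for multivariate polynomial design and the optimality of the moment-SOS hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Optimal designs for polynomial regression can be computed by replacing the moment set of the design space with a semidefinite relaxation. We show how large any such relaxation has to be. For $n\geq8$ factors, regression degree at least two and any compact design space with nonempty interior, every semidefinite relaxation with error $\varepsilon$ has size at least $c\,\varepsilon^{-\gamma_n}$, where $\gamma_n>0$ and $\gamma_n\sim n/28$. The least possible size is therefore $\varepsilon^{-\Theta(n)}$. Under a constraint qualification, the moment-sum-of-squares hierarchy is optimal among all semidefinite relaxations, up to an absolute constant in the exponent. The proof combines the smoothing property of the Radon transform with the matrix Fej\'er--Riesz theorem.
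\end{abstract}

\maketitle

\section{Introduction}

\subsection{Convex design theory and moments}
Suppose that a response depends on $n$ factors $x=(x_1,\ldots,x_n)$ through an unknown polynomial of degree at most $d$, and that it can be observed, with noise, at points of a compact \textit{design space} $\K\subset\R^n$. An \textit{approximate design} is a probability measure $\mu$ on $\K$ which prescribes how the observations are allocated. Its quality is read from the \textit{information matrix}
\[
\int_\K \vv_d(x)\,\vv_d(x)^\top\,d\mu(x),
\]
where $\vv_d(x)$ lists the monomials of degree at most $d$. For instance, a $D$-optimal design maximizes the determinant of this matrix. Since the entries are moments of $\mu$, the usual design problems are convex programs over the \textit{moment set}
\begin{equation}\label{eq:momset}
\Mc_{2d}(\K):=\operatorname{conv}\{\vv_{2d}(x):x\in\K\}.
\end{equation}

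The computational difficulty lies in this set. De Castro, Gamboa, Henrion, Hess and Lasserre \cite{DGHHL17,DGHHL19} replace it by the outer approximations of the moment-sum-of-squares (moment-SOS) hierarchy, and prove that the resulting semidefinite programs (SDP) converge to the design problem. Their relaxation of order $\delta$ involves matrices of size about $\delta^n$, so that accuracy is expensive as soon as there are several factors. One would like to know whether this cost comes from the particular hierarchy, or whether it is inherent in semidefinite programming.

\subsection{State of the art}
The moment set of an interval has an exact description by Hankel matrices. Scheiderer \cite{Sch18}, in his disproof of the Helton--Nie conjecture, showed that $\Mc_{2d}(\K)$ has no exact semidefinite representation if $\K$ is semi-algebraic with nonempty interior and either $n\geq3$, $d\geq2$ or $n=2$, $d\geq3$. Fawzi \cite{Faw21} obtained the analogous statement for separable quantum states.

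These theorems give no rate, and the absence of an exact representation need not be a real obstacle. A disk is not a projection of a polyhedron, yet Ben-Tal and Nemirovski \cite{BN01} approximate it within $\varepsilon$ by a linear program of size $O(\log(1/\varepsilon))$. The logarithm is not even semi-algebraic, yet it has semidefinite approximations whose error decreases exponentially with their size \cite{FSP19}. A construction of this kind for $\Mc_{2d}(\K)$ would supersede the moment-SOS hierarchy at high accuracy.

For the hierarchy itself much is known. The error is $O(\delta^{-2})$ on the ball \cite{Slo22}, and it decays polynomially in general \cite{BMP25}. We refer to \cite{HS26,TB26} for recent work on the sharpness of such degree bounds. A degree bound, however, does not constrain relaxations built in some other way.

Lower bounds valid for \textit{all} semidefinite relaxations were obtained by Lee, Raghavendra and Steurer \cite{LRS15} for combinatorial problems, and were transferred to separable states in \cite{HNW19}. In these results the number of variables tends to infinity. For a fixed design space they do not give a bound that grows as $\varepsilon\to0$. To our knowledge, no lower bound polynomial in $1/\varepsilon$ was known for any fixed convex semi-algebraic set.

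\subsection{Contribution}
We prove that the cost is inherent. For $n\geq8$ put
\begin{equation}\label{eq:gamma}
\gamma_n:=\frac{(n-5)(n-6)(n-7)}{28\,n^2}.
\end{equation}
The ratio $\gamma_n/n$ increases to $1/28$ and is always larger than $1/2400$. Our main result, Theorem~\ref{th-main}, states that for $n\geq8$, $d\geq2$ and every compact $\K\subset\R^n$ with nonempty interior,
\[
\textit{every semidefinite relaxation of $\Mc_{2d}(\K)$ with error $\varepsilon$ has size at least $c\,\varepsilon^{-\gamma_n}$.}
\]
Nothing is assumed on the structure of the relaxation, on its coefficients, or on the number of auxiliary variables. The exponent has the right order in $n$. Under a constraint qualification, any relaxation of size $r$ is therefore matched in accuracy by a moment-SOS relaxation of size $O(r^{K})$, where $K$ is an absolute constant (Theorem~\ref{th-optimal}). For $d\geq4$ the lower bound persists when the relaxation is only required to approximate the values of $D$-optimal design problems with prior information (Theorem~\ref{th-design}).

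The starting point is an idea of Scheiderer, see also \cite{Faw21}. If the matrix which represents a point $x$ has a square root depending smoothly on $x$, then zooming in on $x$ turns nonnegative polynomials into sums of squares, which is impossible. For an approximate representation this argument breaks down, because a small SDP can oscillate at every scale above its accuracy. The construction of \cite{BN01} does exactly that.

We create the missing regularity by averaging along a random hyperplane, and we test the relaxation on polynomials which hardly notice this averaging. The averaged matrix is nearly a trigonometric polynomial in the transversal variable. In one variable the Fej\'er--Riesz theorem provides a smooth square root, with bounds that do not depend on the size of the matrix. This square root may be very irregular in the other variables, but the procedure requires no regularity and can be repeated. After three rounds we obtain a sum of squares close to the Choi--Lam polynomial, a contradiction.

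Composing a fixed hard function with an averaging device is the strategy of \cite{LRS15}, although the entropy argument of that paper is not used here. Pseudorandomness of low-dimensional inner products was exploited in communication complexity in \cite{HHL20}.

\subsection{Outline of the paper}
Section~\ref{sec:notation} defines relaxations, their size and their error, and recalls two facts on factorizations. Section~\ref{sec:average} contains the averaging lemma. The lower bound is proved in Section~\ref{sec:lower}. Its consequences for the hierarchy and for optimal design are drawn in Section~\ref{sec:optimal}. Section~\ref{sec:examples} gives examples and lists the cases that remain open.

\section{Moments and semidefinite relaxations}\label{sec:notation}

\subsection{Polynomials and the moment matrix}
We write $\R[x]_d$ for the real polynomials of total degree at most $d$. A vector $\y=(y_\alpha)_{|\alpha|\leq2d}$ defines the linear functional $L_\y(\sum f_\alpha x^\alpha):=\sum f_\alpha y_\alpha$ on $\R[x]_{2d}$ and the \textit{moment matrix} $\M_d(\y):=(y_{\alpha+\beta})_{|\alpha|,|\beta|\leq d}$. Throughout, $\K\subset\R^n$ is compact with nonempty interior. The set \eqref{eq:momset} is then a convex body in the hyperplane $\{y_0=1\}$.

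The cone of real positive semidefinite $r\times r$ matrices is $\nnd_r$, and $\langle A,B\rangle:=\tr(A^\top B)$. The operator norm is $\|\cdot\|$ and the Frobenius norm is $\|\cdot\|_F$. We put $I:=[-1,1]$.

\subsection{Approximations of the moment set}
\begin{defn}
A convex set $\Cc$ has \textit{size} (at most) $r\geq1$ if $\Cc=\pi(\Lc\cap\nnd_r)$ for an affine space $\Lc$ of symmetric matrices and an affine map $\pi$. It is a \textit{semidefinite relaxation} of $\Mc_{2d}(\K)$ if moreover $\Mc_{2d}(\K)\subseteq\Cc\subseteq\{y_0=1\}$. Its \textit{error} is
\[
\err(\Cc):=\sup\{-L_\y(f)\ :\ \y\in\Cc,\ f\in\R[x]_{2d},\ 0\leq f\leq1\mbox{ on }\K\}.
\]
\end{defn}

Several matrix inequalities count as one block diagonal inequality, and linear equations are free. Comparing support functions shows that $\err(\Cc)$ equals the Hausdorff distance between $\Cc$ and $\Mc_{2d}(\K)$, up to factors depending only on $\K$ and $d$.

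The restriction to outer approximations is harmless. Let $\Cc\subseteq\{y_0=1\}$ be any convex set at a small Hausdorff distance $\varepsilon$ from $\Mc_{2d}(\K)$. Dilating $\Cc$ by a factor $1+O(\varepsilon)$ about a fixed interior point of $\Mc_{2d}(\K)$ produces a relaxation of the same size with error $O(\varepsilon)$.

\subsection{Factorization and rescaling}
The next two lemmas are known, and we include their short proofs. The first is one half of the factorization theorem of \cite{GPT13,FMPTW15}.

\begin{lem}\label{lem-factor}
Let $\Cc\neq\emptyset$ have size $r$. There is a Borel map $V:\Cc\to\nnd_{r+1}$ such that every affine function $A$ which is nonnegative on $\Cc$ satisfies $A(\y)=\langle U_A,V(\y)\rangle$ on $\Cc$, for some $U_A\in\nnd_{r+1}$.
\end{lem}
\begin{proof}
After passing to the smallest face of $\nnd_r$ that contains $\Lc\cap\nnd_r$, we may assume that $\Lc$ contains a positive definite matrix. By SDP duality there are then $U\succcurlyeq0$ and $u\geq0$ with $A(\pi(Z))=\langle U,Z\rangle+u$ for all $Z\in\Lc$. Let $Z(\y)$ be the element of least Frobenius norm in $\Lc\cap\nnd_r\cap\pi^{-1}(\y)$. It is a semi-algebraic, hence Borel, function of $\y$. Take $V(\y)=\operatorname{diag}(Z(\y),1)$ and $U_A=\operatorname{diag}(U,u)$.
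\end{proof}

The second is a form of the rescaling theorem of \cite{BDP15}. Its proof is the Kiefer--Wolfowitz argument for $D$-optimal designs \cite{KW60}.

\begin{lem}\label{lem-rescale}
Let $(U_i)$ and $(V_l)$ be arbitrary families in $\nnd_r$ with $\langle U_i,V_l\rangle\leq2$ for all $i,l$. There are $r\times r$ matrices $S_1,S_2$ such that $U_i':=S_1^\top U_iS_1$ and $V_l':=S_2^\top V_lS_2$ satisfy
\[
\langle U_i',V_l'\rangle=\langle U_i,V_l\rangle,\qquad\tr U_i'\leq r,\qquad\tr V_l'\leq2.
\]
\end{lem}
\begin{proof}
Compress all matrices to the span of the ranges of the $V_l$. A finite sum of the $V_l$ is now positive definite, so the family $(U_i)$ is bounded. Compress again, to the span of the ranges of the $U_i$. Neither operation changes the inner products. If the remaining space is zero we are done.

Otherwise the closed convex hull of the $U_i$ is compact and contains a positive definite matrix. Let $\bar U$ maximize the determinant on it. First order optimality gives $\langle\bar U^{-1},U_i\rangle\leq r$, and convexity gives $\langle\bar U,V_l\rangle\leq2$. Take $U_i'=\bar U^{-1/2}U_i\bar U^{-1/2}$ and $V_l'=\bar U^{1/2}V_l\bar U^{1/2}$, padded with zeros.
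\end{proof}

\section{Averaging along hyperplanes}\label{sec:average}

Let $k\geq1$, $\eta\in(0,1]$ and $h\in(0,\frac14]$. We consider hyperplanes $\{(u,v)\in\R^k\times\R:v=a\cdot u+b\}$ with
\[
a\in\big[-\tfrac1{4k},\tfrac1{4k}\big]^k,\qquad b\in\big[-\tfrac14,\tfrac14\big].
\]
For $(x,t)\in I^k\times I$ and $(\xi,\zeta)\in I^k\times I$ define the point
\begin{equation}\label{eq:omega}
\omega:=\big(u,\ a\cdot u+b+h(t+\eta\zeta)\big)\in I^k\times I,\qquad\mbox{where } u:=\frac{x+\eta\xi}{2}.
\end{equation}
Thus $(x,t)$ are coordinates in a slab of thickness of order $h$ around the hyperplane, and $(\xi,\zeta)$ perturbs each of them by at most $\eta$. The symbol $\E$ denotes the uniform average over the variables in its subscript.

We use the \textit{matrix Fej\'er--Riesz theorem} \cite{Ros68}: if a matrix trigonometric polynomial $P(\tau)$ of degree at most $\lambda$ is positive semidefinite for all real $\tau$, then $P=H^*H$, where $H(\tau)=\sum_{\nu=0}^\lambda H_\nu e^{i\nu\tau}$ and the $H_\nu$ are square matrices.

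In the following lemma it is essential that $\Gamma$ has no regularity and that the constant does not depend on the matrix size $s$.

\begin{lem}\label{lem-average}
Let $\kappa\in(0,1)$ and let $J\geq(k/2+1)/\kappa$ be an integer. Let $\Gamma:I^k\times I\to\nnd_s$ be a Borel map with $\tr\Gamma\leq1$. There are real $2s\times s$ matrix polynomials $T(t)=T_{a,b,x}(t)$ of degree at most $J$, Borel in $(a,b,x)$, such that for all $(x,t)\in I^k\times I$,
\begin{equation}\label{eq:average}
\E_{a,b}\,\big\|\,\E_{\xi,\zeta}\,\Gamma(\omega)-T(t)^\top T(t)\big\|\ \leq\ C\,\eta^{-k/2-1}\,h^{(1-\kappa)(k/2+1)-1}.
\end{equation}
The constant $C$ depends only on $k$ and $J$.
\end{lem}
\begin{proof}
Put $\lambda:=\lceil h^{\kappa-1}\rceil$, so that $\lambda h\leq2h^\kappa\leq2$. Extend $\Gamma(u,\cdot)$ by zero to $[-\pi,\pi]$ and then periodically, and let $\hat\Gamma(u,\nu)$, $\nu\in\mathbb Z$, be its Fourier coefficients. With $u=(x+\eta\xi)/2$ set
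\[
G(\tau):=\E_\xi\,\Gamma(u,a\cdot u+\tau),\qquad \bar G(\tau):=\E_\zeta\,G(\tau+h\eta\zeta).
\]
These functions depend on $(a,x)$, and $\E_{\xi,\zeta}\Gamma(\omega)=\bar G(b+ht)$.

\medskip\noindent\textit{Step 1: high frequencies are small.}
This is the classical smoothing estimate for the Radon transform, see \cite{Nat86}. We have
\[
\hat G(\nu)=e^{i\nu a\cdot x/2}\ 2^{-k}\int_{I^k}\hat\Gamma\Big(\frac{x+\eta\xi}2,\nu\Big)\,e^{i(\nu\eta a/2)\cdot\xi}\,d\xi .
\]
The integral is a Fourier transform in $\xi$, evaluated at the frequency $\nu\eta a/2$. For $\nu\neq0$, integration over $a$ and Plancherel's theorem in $\R^k$ give
\[
\E_a\|\hat G(\nu)\|_F^2\leq C(\eta|\nu|)^{-k}\,\E_\xi\|\hat\Gamma(u,\nu)\|_F^2 .
\]
Let $G_\lambda(\tau):=\sum_{|\nu|\leq\lambda}\hat G(\nu)e^{i\nu\tau}$, which is real symmetric, and let $e(\tau):=\|G(\tau)-G_\lambda(\tau)\|_F$. Since $\|\Gamma\|_F\leq\tr\Gamma\leq1$, Parseval's identity yields
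\begin{equation}\label{eq:tail}
\E_a\int_{-\pi}^{\pi}e(\tau)^2\,d\tau\leq C(\eta\lambda)^{-k},\qquad\mbox{and}\qquad\int_{-\pi}^{\pi}e(\tau)^2\,d\tau\leq2\pi\quad\mbox{for every }a.
\end{equation}

\noindent\textit{Step 2: restoring positivity.}
The Fej\'er kernel $F(\sigma)=\lambda^{-1}\sin^2(\lambda\sigma/2)/\sin^2(\sigma/2)$ has degree less than $\lambda$ and mean one. It satisfies $0\leq F\leq\lambda$ everywhere, and $F\geq\lambda/2$ for $|\sigma|\leq2/\lambda$. Define the nonnegative trigonometric polynomial
\[
R(\tau):=\frac1{\lambda h\eta}\int_{-\pi}^{\pi}F(\sigma)\,e(\tau-\sigma)\,d\sigma .
\]
As $h\eta\leq2/\lambda$, we have $\E_\zeta\,e(\tau+h\eta\zeta)\leq R(\tau)$. Hence
\[
P(\tau):=\E_\zeta\,G_\lambda(\tau+h\eta\zeta)+R(\tau)\,\Id
\]
is a real symmetric trigonometric polynomial of degree at most $\lambda$ with
\begin{equation}\label{eq:sandwich}
0\ \preccurlyeq\ \bar G(\tau)\ \preccurlyeq\ P(\tau)\ \preccurlyeq\ \bar G(\tau)+2R(\tau)\,\Id\qquad\mbox{for all }\tau.
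\end{equation}
By the first bound in \eqref{eq:tail} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:first}
\E_{a,b}\|\bar G(b+ht)-P(b+ht)\|\leq C\,\E_a\int_{-\pi}^\pi R\leq\frac{C}{\lambda h\eta}\,(\eta\lambda)^{-k/2}\leq C\,\eta^{-k/2-1}h^{(1-\kappa)(k/2+1)-1}.
\end{equation}
The second bound in \eqref{eq:tail} gives $R\leq C/(h\eta)$. Thus $\|P(\tau)\|\leq C/(h\eta)$ for all $\tau$, by \eqref{eq:sandwich}.

\medskip\noindent\textit{Step 3: the square root.}
Write $P=H^*H$ by the Fej\'er--Riesz theorem. By semi-algebraic choice, the coefficients of $H$ can be taken to be Borel functions of those of $P$. Stack the real and imaginary parts of $H$ into a real $2s\times s$ trigonometric polynomial $B$ of degree at most $\lambda$. Since $P$ is real, $P=B^\top B$. In particular $\|B\|_\infty^2:=\sup_\tau\|B(\tau)\|^2\leq C/(h\eta)$.

Bernstein's inequality, applied to $p^\top B(\tau)q$ for unit vectors $p,q$, gives $\|B^{(i)}\|_\infty\leq\lambda^i\|B\|_\infty$. Let $T(t)$ be the Taylor polynomial of degree $J$ of $t\mapsto B(b+ht)$ at $0$. For $t\in I$ we get
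\[
\|B(b+ht)-T(t)\|\leq(2h^\kappa)^{J+1}\|B\|_\infty,\qquad\|T(t)\|\leq C\|B\|_\infty .
\]
Therefore
\[
\|P(b+ht)-T(t)^\top T(t)\|\leq C\,\frac{h^{\kappa(J+1)}}{h\eta}\leq C\,\eta^{-1}h^{k/2},
\]
which is bounded by the right hand side of \eqref{eq:average}. Together with \eqref{eq:first}, this proves the lemma.
\end{proof}

\section{The lower bound}\label{sec:lower}

In this section $n\geq8$. We fix a small $\kappa>0$, to be chosen in terms of $n$, and put $J:=\lceil n/\kappa\rceil$. Until Theorem~\ref{th-main}, constants depend only on $n$ and $\kappa$.

\subsection{Certificates}
For $j\in\{0,1,2,3\}$ we split the $n$ variables into $x\in\R^{n-j}$ and $w\in\R^j$. Let $\Fc_j$ be the set of polynomials $f(x,w)$ such that
\begin{itemize}
\item $f$ has total degree at most $4$, and degree at most $2$ in each of $w_1,\ldots,w_j$;
\item $f\geq0$ on $\R^n$ and $f\leq1$ on $I^n$.
\end{itemize}
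The coefficients of these polynomials are uniformly bounded. Let $\z(w)$ be the vector of the $(J+1)^j$ monomials of degree at most $J$ in each $w_i$. For $j=0$ it is the number $1$.

\begin{defn}\label{def:cert}
A \textit{$j$-certificate of size $r$ and error $\varepsilon$} consists of matrices $U_f\in\nnd_r$, $f\in\Fc_j$, and of Borel maps $\Gamma:I^{n-j}\to\nnd_{(J+1)^jr}$ and $E:I^{n-j}\to[0,\infty]$, such that $\E_xE(x)\leq\varepsilon$ and
\begin{equation}\label{eq:cert}
\big|f(x,w)-\big\langle\z(w)\z(w)^\top\otimes U_f,\ \Gamma(x)\big\rangle\big|\leq E(x)\qquad\mbox{for all }f\in\Fc_j,\ (x,w)\in I^n.
\end{equation}
\end{defn}

For fixed $f$ and $x$, the inner product in \eqref{eq:cert} is a positive semidefinite quadratic form in $\z(w)$. So it is a sum of squares of polynomials in $w$, while its dependence on $x$ is arbitrary. A relaxation will provide a $0$-certificate. At the other end there is an obstruction which does not involve the size.

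\begin{lem}\label{lem-end}
There is $\varepsilon_\star\in(0,1]$ such that no $3$-certificate, of any size, has error $\varepsilon_\star$.
\end{lem}
\begin{proof}
The polynomial of Choi and Lam \cite{CL77},
\[
Q(w):=1+w_1^2w_2^2+w_2^2w_3^2+w_3^2w_1^2-4w_1w_2w_3,
\]
is nonnegative by the inequality of arithmetic and geometric means, and $Q/8\in\Fc_3$. It is not a sum of squares. Indeed, its Newton polytope would only allow squares of combinations of $1$, $w_1w_2$, $w_2w_3$, $w_3w_1$, and these do not produce $w_1w_2w_3$.

The cone $\{\z^\top S\z:S\succcurlyeq0\}$ is closed, because $\tr S\leq C\,\E_w\,\z(w)^\top S\z(w)$ for $S\succcurlyeq0$. So $Q/8$ is at a positive distance from it in the uniform norm on $I^3$. By \eqref{eq:cert}, $E(x)$ is at least this distance for every $x$.
\end{proof}

\subsection{Gaining one polynomial variable}

\begin{prop}\label{prop-step}
Let $j\in\{0,1,2\}$, $k:=n-j-1$ and $\beta:=(1-\kappa)(k/2+1)-3$. Suppose that there is a $j$-certificate of size $r$ and error $\varepsilon$. Then for all $\eta\in(0,1]$ and $h\in(0,\frac14]$ there is a $(j+1)$-certificate of size $r$ and error
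\begin{equation}\label{eq:step}
C\big(\eta^2+\varepsilon\,h^{-2}+r\,\eta^{-k/2-1}h^{\beta}\big).
\end{equation}
\end{prop}
\begin{proof}
Let $(U,\Gamma,E)$ be the given certificate. We write its variables as $(u,v)\in I^k\times I$ and $w\in I^j$. The variables of the new certificate will be $x\in I^k$ and $(w,t)\in I^j\times I$.

\medskip\noindent\textit{Step 1: normalization.}
Replace $\Gamma$ by zero wherever $E>1$. This preserves \eqref{eq:cert}, since $0\leq f\leq1$ on $I^n$. All the inner products in \eqref{eq:cert} are now at most $2$. They can be written $\langle U_f,V(u,v,w)\rangle$ with
\[
V(u,v,w):=(\z(w)\otimes\Id)^\top\,\Gamma(u,v)\,(\z(w)\otimes\Id)\in\nnd_r .
\]
Apply Lemma~\ref{lem-rescale}, replacing $U_f$ by $S_1^\top U_fS_1$ and $\Gamma$ by $(\Id\otimes S_2)^\top\Gamma(\Id\otimes S_2)$. Then $\tr U_f\leq r$ and $\langle\z(w)\z(w)^\top\otimes\Id,\Gamma\rangle\leq2$. As $\E_w\,\z(w)\z(w)^\top$ is positive definite, we have obtained
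\begin{equation}\label{eq:normal}
\tr U_f\leq r,\qquad\tr\Gamma\leq C.
\end{equation}
Let $T=T_{a,b,x}$ be given by Lemma~\ref{lem-average} for this map $\Gamma$. The bound $\tr\Gamma\leq C$ in place of $1$ only changes the constant in \eqref{eq:average}.

\medskip\noindent\textit{Step 2: the new matrices.}
Fix $(a,b)$ for the moment. For $f\in\Fc_{j+1}$ define
\[
g(u,v,w):=\frac{h^2}{C_0}\,f\Big(2u,\ w,\ \frac{v-a\cdot u-b}{h}\Big).
\]
This polynomial is nonnegative, has total degree at most $4$, and has degree at most $2$ in each $w_i$. Since $f$ has bounded coefficients and degree at most $2$ in its last variable, we have $g\leq1$ on $I^n$ for a suitable $C_0=C_0(n)$. So $g\in\Fc_j$, and we set
\[
U_f':=C_0h^{-2}U_g .
\]
Next write $T_{a,b,x}(t)=\sum_{i=0}^Jt^iT_i$ and let $\Gamma'(x)$ be the block matrix $(T_i^\top T_{l})_{0\leq i,l\leq J}$. It is positive semidefinite, of size $(J+1)^{j+1}r$, and does not depend on $f$. Order the monomials so that $\z(w,t)=(1,t,\ldots,t^J)^\top\otimes\z(w)$. With $A:=\z(w)\z(w)^\top\otimes U_f'$ we then have
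\begin{equation}\label{eq:newpair}
\big\langle\z(w,t)\z(w,t)^\top\otimes U_f',\ \Gamma'(x)\big\rangle=\big\langle A,\ T(t)^\top T(t)\big\rangle .
\end{equation}
Note that $A\succcurlyeq0$ and that $\tr A\leq Crh^{-2}$ by \eqref{eq:normal}.

\medskip\noindent\textit{Step 3: the error.}
Apply \eqref{eq:cert} to $g$ at the point $\omega$ of \eqref{eq:omega}. After multiplication by $C_0h^{-2}$ it reads
\[
\big|f(x+\eta\xi,\ w,\ t+\eta\zeta)-\langle A,\Gamma(\omega)\rangle\big|\leq C_0h^{-2}E(\omega).
\]
Since $(\xi,\zeta)$ has mean zero, the average of the first term over $(\xi,\zeta)$ is $f(x,w,t)+O(\eta^2)$. Hence
\begin{equation}\label{eq:pointwise}
\big|f(x,w,t)-\langle A,T(t)^\top T(t)\rangle\big|\leq C\,D_{a,b}(x,t),
\end{equation}
where
\[
D_{a,b}(x,t):=\eta^2+h^{-2}\,\E_{\xi,\zeta}E(\omega)+r\,h^{-2}\,\big\|\E_{\xi,\zeta}\Gamma(\omega)-T(t)^\top T(t)\big\| .
\]
This bound depends neither on $f$ nor on $w$. The expression inside the absolute value in \eqref{eq:pointwise} is a polynomial of degree at most $2J$ in $t$. Let $t_0,\ldots,t_{2J}$ be equally spaced in $I$. By Lagrange interpolation and \eqref{eq:newpair}, the pair $(U',\Gamma')$ satisfies \eqref{eq:cert} with
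\[
E'(x):=C\sum_{i=0}^{2J}D_{a,b}(x,t_i).
\]

It remains to choose $(a,b)$. For fixed $a,t,\xi,\zeta$ and uniformly distributed $(x,b)$, the point $\omega$ has Lebesgue density at most $2$ on $I^{k+1}$. Thus $\E_{x,b}E(\omega)\leq C\varepsilon$. Together with \eqref{eq:average}, this shows that $\E_{a,b}\E_xE'(x)$ is at most \eqref{eq:step}. So $\E_xE'(x)$ is at most \eqref{eq:step} for some $(a,b)$.
\end{proof}

\subsection{Asymptotics}
We now apply Proposition~\ref{prop-step} three times.

\begin{prop}\label{prop-zero}
There is $c=c(n)>0$ such that every $0$-certificate of size $r$ has error at least $c\,r^{-1/\gamma_n}$.
\end{prop}
\begin{proof}
In the three steps $k$ takes the values $n-1$, $n-2$ and $n-3$, which are at least $5$. As $\kappa\to0$ we have $\beta\to(k-4)/2$. So $\beta>0$ if $\kappa$ is small.

Given $\varepsilon'\in(0,1]$, choose
\[
\eta=c_1(\varepsilon')^{1/2},\qquad h=c_2\Big(\frac{(\varepsilon')^{(k+6)/4}}{r}\Big)^{1/\beta},
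\]
where first $c_1$ and then $c_2$ are sufficiently small constants. The first and third terms of \eqref{eq:step} then contribute at most $\varepsilon'/3$ each. So does the second, provided that
\begin{equation}\label{eq:recursion}
\varepsilon\leq c_3\,(\varepsilon')^{1+\frac{k+6}{2\beta}}\ r^{-2/\beta}.
\end{equation}
Under this condition a $j$-certificate with error $\varepsilon$ yields a $(j+1)$-certificate with error $\varepsilon'$.

Start from Lemma~\ref{lem-end} and use \eqref{eq:recursion} backwards. We find that no $j$-certificate of size $r$ has error $c\,r^{-\alpha_j}$, where
\[
\alpha_3=0,\qquad\alpha_j=\Big(1+\frac{k+6}{2\beta}\Big)\alpha_{j+1}+\frac2\beta,\qquad k=n-j-1 .
\]
The exponents are continuous in $\kappa$. At $\kappa=0$ the recursion reads $\alpha_j=((2k+2)\alpha_{j+1}+4)/(k-4)$, and gives
\[
\alpha_2=\frac4{n-7},\qquad\alpha_1=\frac{12(n-3)}{(n-6)(n-7)},\qquad\alpha_0=\frac{28n^2-124n+168}{(n-5)(n-6)(n-7)}<\frac1{\gamma_n}.
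\]
Fix $\kappa=\kappa(n)>0$ so small that $\alpha_0\leq1/\gamma_n$ still holds. The notion of a $0$-certificate does not depend on $\kappa$, and the claim follows.
\end{proof}

\begin{thm}\label{th-main}
Let $n\geq8$, $d\geq2$, and let $\K\subset\R^n$ be compact with nonempty interior. Let $\gamma_n$ be given by \eqref{eq:gamma}. There is $c=c(\K)>0$ such that every semidefinite relaxation $\Cc$ of $\Mc_{2d}(\K)$ of size $r$ satisfies
\[
\err(\Cc)\ \geq\ c\,r^{-1/\gamma_n}.
\]
\end{thm}
\begin{proof}
An affine change of variables preserves size and error, so we may assume that $I^n\subseteq\K$. We may also assume that $\varepsilon:=\err(\Cc)$ is finite. There is $C=C(\K)$ with $0\leq f\leq C$ on $\K$ for all $f\in\Fc_0$. Hence $\y\mapsto L_\y(f)+C\varepsilon$ is nonnegative on $\Cc$. By Lemma~\ref{lem-factor},
\[
f(x)+C\varepsilon=\big\langle U_f,\ V(\vv_{2d}(x))\big\rangle\qquad\mbox{for all }f\in\Fc_0,\ x\in I^n .
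\]
This is a $0$-certificate of size $r+1\leq2r$ and error $C\varepsilon$. Now apply Proposition~\ref{prop-zero}.
\end{proof}

\section{Consequences for the hierarchy and for optimal design}\label{sec:optimal}

\subsection{Optimality of the hierarchy}
Suppose that
\begin{equation}\label{eq:semialg}
\K=\{x\in\R^n:g_1(x)\geq0,\ldots,g_m(x)\geq0\},\qquad g_1(x)=1-\|x\|^2,
\end{equation}
with polynomials $g_i$, and put $g_0:=1$. The moment-SOS relaxation $\Mc^{\mathsf{SDP}}_\delta$ used in \cite{DGHHL17} consists of the vectors $\y$ with $y_0=1$ such that $L_\y$ extends to a functional on $\R[x]_{2(d+\delta)}$ which is nonnegative on all products $g_iq^2$ in that space. It has size $O(\delta^n)$.

We say that the \textit{constraint qualification} holds if at each point of $\K$ the gradients of the active constraints are linearly independent. In this case, by \cite{BMP25}, there is an absolute constant $\theta$ with the following property. If $f\in\R[x]_{2d}$ satisfies $0\leq f\leq1$ on $\K$ and $\varepsilon\in(0,1]$, then $f+\varepsilon=\sum_i\sigma_ig_i$ with sums of squares $\sigma_i$ of degree at most $C(g,d)\,\varepsilon^{-\theta}$. This result is used only in part b) below.

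\begin{thm}\label{th-optimal}
Let $n\geq8$, $d\geq2$, and let $\K\subset\R^n$ be compact with nonempty interior. Then
\begin{enumerate}[label={\alph*)}]
\item The least size $s(\varepsilon)$ of a semidefinite relaxation of $\Mc_{2d}(\K)$ with error at most $\varepsilon\in(0,1]$ satisfies
\[
c\,\varepsilon^{-n/2400}\ \leq\ c\,\varepsilon^{-\gamma_n}\ \leq\ s(\varepsilon)\ \leq\ C\,\varepsilon^{-n}.
\]
\item Let $\K$ be given by \eqref{eq:semialg} and assume the constraint qualification. For every semidefinite relaxation $\Cc$ of size $r$ there is $\delta$ such that $\err(\Mc^{\mathsf{SDP}}_\delta)\leq\err(\Cc)$ and $\Mc^{\mathsf{SDP}}_\delta$ has size at most $C\,r^{K}$. Here $K$ is an absolute constant.
\end{enumerate}
The constants $c,C>0$ depend only on $d$, on $\K$ and, in b), on its description.
\end{thm}
\begin{proof}
\begin{enumerate}[label={\alph*)}]
\item The lower bound is Theorem~\ref{th-main}. For the upper bound take an $\varepsilon$-net of $\K$ with $O(\varepsilon^{-n})$ points. The convex hull of the corresponding vectors $\vv_{2d}(x)$ is the image of a simplex, so it has size $O(\varepsilon^{-n})$. It lies within Hausdorff distance $O(\varepsilon)$ of $\Mc_{2d}(\K)$. Dilate it as in Section~\ref{sec:notation}, and rescale $\varepsilon$.
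\item Put $\varepsilon:=c\,r^{-1/\gamma_n}\leq\err(\Cc)$, with $c\leq1$ as in Theorem~\ref{th-main}. By the representation quoted above, $\err(\Mc^{\mathsf{SDP}}_\delta)\leq\varepsilon$ for some $\delta=O(\varepsilon^{-\theta})$. The size is $O(\delta^n)=O(r^{\theta n/\gamma_n})$, so $K=2400\,\theta$ works.\qedhere
\end{enumerate}
\end{proof}

\subsection{The error on design problems}
No lower bound of this kind can hold for one fixed design problem. By the equivalence theorem \cite{KW60}, the single inequality $L_\y(p_d^\star)\leq\binom{n+d}{n}$ makes a relaxation exact for $D$-optimality, where $p_d^\star$ is the Christoffel polynomial of the optimal design. But this inequality presupposes the solution.

We therefore test a relaxation on a family of problems. Let $M_0\succ0$ be a matrix of prior information, and consider the Bayesian $D$-optimal value
\[
\rho(\Cc,M_0):=\sup\{\log\det(M_0+\M_d(\y))\ :\ \y\in\Cc,\ \M_d(\y)\succcurlyeq0\}.
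\]
The worst error made by $\Cc$ on these problems is
\[
\Delta(\Cc):=\sup_{M_0\succ0}\ \big(\rho(\Cc,M_0)-\rho(\Mc_{2d}(\K),M_0)\big).
\]

\begin{thm}\label{th-design}
Let $n\geq8$, $d\geq4$, and let $\K\subset\R^n$ be compact with nonempty interior. There is $c=c(\K,d)>0$ such that every semidefinite relaxation $\Cc$ of $\Mc_{2d}(\K)$ of size $r$ satisfies $\Delta(\Cc)\geq c\,r^{-1/\gamma_n}$.
\end{thm}
\begin{proof}
We may assume that $\Delta:=\Delta(\Cc)\leq1$. The set $\Cc':=\{\y\in\Cc:\M_d(\y)\succcurlyeq0\}$ is a relaxation of size $r+\binom{n+d}n$.

Let $f\in\R[x]_4$ satisfy $0\leq f\leq1$ on $\K$, and write $1-f=\varphi^\top\vv_d$. Take $M_0=(\varphi\varphi^\top+\tau\,\Id)^{-1}$ with $\tau>0$. For $\y\in\Cc'$,
\[
\lim_{\tau\to0}\ \frac{\det(M_0+\M_d(\y))}{\det M_0}=1+\varphi^\top\M_d(\y)\varphi=1+L_\y\big((1-f)^2\big).
\]
On the compact set $\Mc_{2d}(\K)$ the convergence is uniform and the limit is at most $2$. So the limit is at most $2e^\Delta$ for every $\y\in\Cc'$. Since $\M_d(\y)\succcurlyeq0$, the Cauchy--Schwarz inequality gives
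\[
\big(1-L_\y(f)\big)^2\leq L_\y\big((1-f)^2\big)\leq2e^\Delta-1\leq e^{2\Delta}.
\]
Hence $-L_\y(f)\leq e^\Delta-1\leq2\Delta$. The truncation of $\Cc'$ to moments of order at most four is thus a relaxation of $\Mc_4(\K)$ with error at most $2\Delta$, and Theorem~\ref{th-main} applies.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The unit ball}
On the unit ball, Slot \cite{Slo22} proved that $\err(\Mc^{\mathsf{SDP}}_\delta)=O(\delta^{-2})$. Hence, for $n\geq8$ and already for quadratic regression,
\[
c\,\varepsilon^{-\gamma_n}\leq s(\varepsilon)\leq C\,\varepsilon^{-n/2},
\]
and the hierarchy attains the upper bound. In Theorem~\ref{th-optimal} b) one can then take $K=n/(2\gamma_n)$, which tends to $14$ as $n\to\infty$.

\subsection{Separable states}
The method also makes Fawzi's theorem \cite{Faw21} quantitative, from local dimension nine on. Let $\mathrm{Sep}_m$ be the convex hull of the matrices $P_1\otimes P_2$, where $P_1,P_2$ are orthogonal projectors of rank one on $\mathbb C^m$.

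\begin{cor}
Let $m\geq9$ and $\varepsilon\in(0,1]$. If $\Cc\supseteq\mathrm{Sep}_m$ has size $r$ and lies within Hausdorff distance $\varepsilon$ of $\mathrm{Sep}_m$, then $r\geq c(m)\,\varepsilon^{-\gamma_{m-1}/2}$.
\end{cor}
\begin{proof}
Put $n=m-1$. The quantity
\[
q:=\|P_1-P_2\|_F^2+\|P_1-\overline{P_2}\|_F^2=4-2\tr(P_1P_2)-2\tr(P_1P_2^\top)
\]
is an affine function of $P_1\otimes P_2$. Write a unit vector in the range of $P_1$ as $p+ip'$ with real $p\perp p'$ and $\|p'\|\leq\|p\|$, which is possible after a change of phase. Then $2\|p'\|\leq\|P_1-\overline{P_1}\|_F\leq2\sqrt q$. So both projectors are within $C\sqrt q$ of the real projector $pp^\top/\|p\|^2$.

For $f\in\Fc_0$, write its homogenization of degree four as $p\mapsto\langle H_f,pp^\top\otimes pp^\top\rangle$, with $H_f$ real symmetric and $\|H_f\|\leq C$. This form is nonnegative. Therefore
\[
\langle H_f,P_1\otimes P_2\rangle\geq-C\sqrt q\geq-C\big(\sqrt\varepsilon+q/\sqrt\varepsilon\big).
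\]
The affine function $\langle H_f,\cdot\rangle+Cq/\sqrt\varepsilon$ has Lipschitz constant $O(1/\sqrt\varepsilon)$, so it is at least $-C'\sqrt\varepsilon$ on $\Cc$. Add $C'\sqrt\varepsilon$, apply Lemma~\ref{lem-factor}, and evaluate at $P_1=P_2=$ the projector onto $(1,x)$, for $x\in I^n$. There $q=0$, and multiplication by $(1+\|x\|^2)^2$ gives a $0$-certificate of size $r+1$ and error $O(\sqrt\varepsilon)$. Proposition~\ref{prop-zero} concludes the proof.
\end{proof}

\subsection{Few factors}
Some restriction on $n$ and $d$ is necessary. The moment set has an exact semidefinite representation for an interval and any $d$, and for a ball and $d=1$. Our threshold $n\geq8$ comes from the last application of Proposition~\ref{prop-step}: averaging over $n-3$ directions gains $(n-3)/2$ derivatives, and more than two are needed.

We do not know whether a polynomial lower bound holds for $2\leq n\leq7$ in the cases where \cite{Sch18} excludes an exact representation. The exact growth of the exponent for the ball, between $n/28$ and $n/2$, is not determined by our argument either.

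\end{document}
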